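\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\mathrm{Hilb}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfm}{\mathfrak{m}}
\DeclareMathOperator{\mrc}{mrc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
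\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title[MRC dimension of Hilbert schemes of points]{Components of the Hilbert scheme of points with MRC dimension of maximal order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq 3$ and every large $d$, we construct an irreducible component of the Hilbert scheme of $d$ points of $\AA^n$ whose maximal rationally connected quotient has dimension at least $c_n d^{2-2/n}$, with $c_n>0$. This is a positive proportion of the dimension of the Hilbert scheme itself. Both the range of $n$ and the exponent are optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Hilb_d(\AA^n)$ be the Hilbert scheme of subschemes of length $d$ of complex affine $n$-space. For $n\leq 2$, it is a smooth rational variety \cite{Fogarty}. For $n\geq 3$ and large $d$, Iarrobino \cite{Iarrobino} showed that it is reducible, by finding inside it Grassmannians whose dimension has order $d^{2-2/n}$. Brian\c{c}on and Iarrobino \cite{BI} proved that there is nothing of larger order:
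\begin{equation}\label{EqBI}
\dim \Hilb_d(\AA^n)\leq C_n\, d^{2-2/n}
\end{equation}
for a constant $C_n$.

We study how far the irreducible components, with their reduced structure, can be from rational. Farkas, Pandharipande, and Sammartano \cite{FPS} found the first irrational components. For $n\geq 12$, they construct components which dominate moduli spaces of curves, and deduce that the MRC dimension (the dimension of the maximal rationally connected quotient) is unbounded as $d$ varies. They give no bound on the number of points required. They raise this as a question, and they ask what happens for $n<12$, especially for $n=3$. The following problem combines these questions.

\begin{problem}\label{ProblemGrowth}
{\em Let $\mathsf{M}_n(d)$ be the largest MRC dimension of an irreducible component of $\Hilb_d(\AA^n)$. For which $n$ is $\mathsf{M}_n(d)$ unbounded, and how fast does it grow?}
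\end{problem}

Theorem \ref{MainTheorem} answers Problem \ref{ProblemGrowth} up to a constant factor. For every $n\geq 3$, there is $c_n>0$ such that
$$c_n\, d^{2-2/n}\ \leq\ \mathsf{M}_n(d)\ \leq\ C_n\, d^{2-2/n}\qquad\text{for all } d\gg 0\, .$$
In particular, irrational components exist if and only if $n\geq 3$.

In Section \ref{SectionReduction}, we reduce the problem to finding graded modules on a complete intersection curve singularity which have no deformations of negative weight. In Section \ref{SectionJacobians}, we restrict the rational curves in two families of Jacobians. These restrictions are used twice in Section \ref{SectionComponents}. They bound the MRC dimension from below. They also exclude deformations of negative weight, since the hyperplane sections of such a deformation would trace out a rational curve.

Like \cite{FPS}, we follow Jelisiejew \cite{JElementary,JPathologies} in using a $\mathbb{G}_m$-action to map a component of the Hilbert scheme onto a space of graded objects. We do not use TNT frames. Instead, we control the negative Bia\l{}ynicki-Birula fibre only as a set, as is done by computer in \cite{JS,JFourfolds}. The relation between deformations of negative weight and hyperplane sections is Pinkham's \cite{Pinkham}. The principle that a curve with non-uniruled moduli cannot move in a linear system is classical, see \cite{HM,Benzo}. For the birational geometry of the universal Jacobian, see \cite{FV}.

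The exponent has a simple origin. A complete intersection of $n-1$ forms with degrees of order $k$ is a cone over $D\asymp k^{n-1}$ points. Our graded modules of rank one on this cone are given by boundedly many subspaces of $\CC^D$. We find a family of them with MRC dimension of order $D^2\asymp k^{2n-2}$, and they embed as ideals of colength $d=O(k^n)$.

\section{Preliminaries}\label{SectionPrelims}

We work over $\CC$.

\subsection*{Rational curves}
We write $\mrc(X)$ for the dimension of the MRC quotient $MRC(X)$ of a smooth projective model of a variety $X$, see \cite[Section IV.5]{Kollar}. The map $X\dashrightarrow MRC(X)$ contracts all rational curves through a very general point, and two general points of a general fibre are joined by a rational curve. The quotient is not uniruled \cite{GHS}. If $X$ dominates $Y$, or just $MRC(Y)$, then $\mrc(X)\geq \mrc(Y)$.

By a rational curve in a variety $T$ we mean a rational map $\P^1\dashrightarrow T$. A {\em covering family} is a dominant rational map $\P^1\times U\dashrightarrow T$. Rational curves are parametrized by countably many varieties. Hence, by Noetherian induction, a property of the general member of every covering family holds for every rational curve through a very general point.

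\subsection*{Fibred surfaces}
Let $\pi\colon X\to\P^1$ be a fibration of a smooth projective surface in curves of genus at least $2$. Set
$$\cH=\pi_*\omega_{X/\P^1}\, ,\qquad \chi=\deg\cH\, .$$
The bundle $\cH$ is dual to $R^1\pi_*\cO_X$, does not depend on the birational model, and is globally generated by Fujita's theorem \cite{Fujita}. Let $\omega_0$ be the relative canonical class of the relatively minimal model $X_0$. Then $\omega_0$ is nef, and
\begin{equation}\label{EqNoether}
12\chi=\omega_0^2+\sum_{b\in\P^1}\epsilon_b\, ,
\end{equation}
where $\epsilon_b$ is the topological Euler characteristic of the fibre of $X_0$ over $b$ minus that of a smooth fibre. A singular fibre has $\epsilon_b\geq 1$, and a fibre with $r$ components has $\epsilon_b\geq r-1$. If there is no singular fibre, then $X_0$ is a product. See \cite[Chapter III]{BHPV}.

\subsection*{Lifts and deformations}
Let $S=\CC[x_1,\ldots,x_n]$, with homogeneous maximal ideal $\mfm$, and let $M$ be a finitely generated graded $S$-module. A {\em deformation} of $M$ is a flat family of graded $S$-modules over a local base, with special fibre $M$. A {\em lift} of $M$ is a finitely generated graded $S[w]$-module $\widetilde M$ on which $w$ is a nonzerodivisor, with $\widetilde M/w\widetilde M=M$. Here $\deg w=1$. The lift is {\em trivial} if it is isomorphic to $M[w]$. We use four standard facts.

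\begin{enumerate}
\item[(D1)] A submodule $M'\subseteq M$ extends, with flat quotient, to every lift of $M$ if $\Ext^1_S(M',M/M')_{<0}=0$. It extends \'etale locally to every deformation of $M$ if $\Ext^1_S(M',M/M')_0=0$.
\item[(D2)] If $M$ is a module over $A=S/I$ and $\Ext^1_A(M,M)_{<0}=0$, then every lift which is an $A[w]$-module is trivial.
\item[(D3)] If $\Ext^1_S(M,\Phi)_0=0$, then an injection $M\to\Phi$ extends to every deformation of $M$, with flat cokernel.
\item[(D4)] Suppose that $M\to M'$ is bijective in degrees $\leq j$, and that $\Tor_r(M,\CC)$ lives in degrees $\leq j$ for $r\leq 2$. Then the generators and relations of degree $\leq j$ of a deformation of $M'$ present a deformation of $M$.
\end{enumerate}
For (D4), deform a minimal resolution of $M'$ and take the subcomplex generated in degrees $\leq j$. Its first three terms reduce to the beginning of a resolution of $M$, so its cokernel is flat. Compare \cite[Proposition 3.1]{Erman}.

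\subsection*{Lattices}
Let $\Gamma\subset\P^{n-1}$ be a finite set, with homogeneous coordinate ring $A_\Gamma=S/I_\Gamma$. The graded total ring of fractions of $A_\Gamma$ is
$$\Lambda_\Gamma=\bigoplus_{j\in\mathbb{Z}}H^0(\cO_\Gamma(j))\cong\prod_{p\in\Gamma}\CC[t,t^{-1}]\, .$$
A {\em lattice} on $\Gamma$ is a finitely generated graded submodule $F\subset\Lambda_\Gamma$ which agrees with $\Lambda_\Gamma$ in large degrees. Its {\em width} is the number of $j$ with $0\neq F_j\neq(\Lambda_\Gamma)_j$. Multiplication by a general linear form identifies shifts of lattices with lattices. Every homomorphism of lattices is multiplication by an element of $\Lambda_\Gamma$.

Let $F,F'$ be lattices on subsets $\Delta,\Delta'$ of $\Gamma$. Since $\Lambda_{\Delta'}$ is an injective graded $A_\Gamma$-module,
\begin{equation}\label{EqExtA}
\Ext^1_{A_\Gamma}(F,F')=\Hom(F,\Lambda_{\Delta'}/F')\,\big/\,\Hom(F,\Lambda_{\Delta'})\, .
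\end{equation}
If $\Delta\cap\Delta'=\emptyset$, then some form kills $F$ and is invertible on $\Lambda_{\Delta'}$, so that
\begin{equation}\label{EqExtS}
\Ext^1_S(F,F')=\Hom(F,\Lambda_{\Delta'}/F')\, .
\end{equation}

\subsection*{Complete intersections}
From now on, $n\geq 3$ and $k$ is large. We consider reduced complete intersections
$$\Gamma=V(f_1,\ldots,f_{n-1})\subset\P^{n-1}\quad\text{of type } (k,\ldots,k,a),\qquad a=14(n-2)k\, ,$$
such that the curve $C=V(f_1,\ldots,f_{n-2})$ is smooth. Let $g$ be the genus of $C$, and set
$$D=|\Gamma|=14(n-2)k^{n-1}\geq 28g\, ,\qquad \tau=(n-2)k+a-n+1\, .$$
The rings $A_\Gamma$ and $\Lambda_\Gamma$ agree in degrees $\geq\tau$. By the uniform position theorem \cite[Chapter III]{ACGH}, the variety of such $\Gamma$ with ordered points is irreducible. For general $\Gamma$, any $D-g$ of its points are general points of $C$. Any number of them which is bounded independently of $k$ are general points of $\P^{n-1}$.

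\section{Reduction to lattices}\label{SectionReduction}

Let $\cP$ be the quasi-projective scheme of pairs $(\Gamma,F)$, where $\Gamma$ is a complete intersection as above and $F$ is a lattice on $\Gamma$ with a fixed Hilbert function. We give a criterion for the MRC quotient of a component of $\cP$ to be dominated by a component of a Hilbert scheme of points.

A {\em lift} of $(\Gamma,F)$ consists of forms $\tilde f_i\in S[w]$ reducing to the $f_i$, and a lift $\widetilde F$ of $F$ which is killed by them. The pair is {\em rigid} if, for every lift, there is a translation $x_i\mapsto x_i+c_iw$ after which $(\tilde f_1,\ldots,\tilde f_{n-1})=I_\Gamma S[w]$ and $\widetilde F$ is trivial. No condition is imposed on infinitesimal lifts.

A component $Y$ of $\cP$ is {\em balanced} if it has a dense open subset in which any two pairs $(\Gamma,F)$, $(\Gamma,F')$ with the same $\Gamma$ satisfy $\Hom(F,F')_{<0}=0$. To check this condition, define the slope of a lattice on a finite set $\Gamma$ by
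$$\mu(F)=\frac1{|\Gamma|}\sum_j j\,(\dim F_j-\dim F_{j-1})\, .$$
We say that $F$ is {\em semistable} if $\mu(F|_\Delta)\leq\mu(F)$ for all nonempty $\Delta\subseteq\Gamma$, where $F|_\Delta$ is the image of $F$ in $\Lambda_\Delta$. Equivalently, $\mu(F\cap\Lambda_\Delta)\geq\mu(F)$ for all such $\Delta$.

\begin{lemma}\label{LemmaBalanced}
A component $Y$ is balanced if it contains a pair $(\Gamma,F)$ satisfying one of the following conditions.
\begin{enumerate}
\item[(a)] $F$ is semistable.
\item[(b)] For some $j$, we have $F_j=(\Lambda_\Gamma)_j$, and no nonzero element of $F_{j-1}$ is supported at a single point.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions are open. Suppose that $F,F'$ satisfy the same one, and that $\theta F\subseteq F'$ for some $\theta\neq0$ of negative degree, with support $\Delta$. In case (a),
$$\mu(F')\leq\mu(F'\cap\Lambda_\Delta)\leq\mu(\theta F)<\mu(F|_\Delta)\leq\mu(F)=\mu(F')\, ,$$
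which is absurd. In case (b), $F'_{j-1}$ contains $(\Lambda_\Delta)_{j-1}$, which is excluded.
\end{proof}

\begin{thm}\label{TheoremReduction}
Let $Y$ be a balanced component of $\cP$ which contains a rigid pair $(\Gamma,F)$. Then, for all $d\geq D\,(\tau+1+\operatorname{width}F)$, some irreducible component of $\Hilb_d(\AA^n)$ has MRC dimension at least $\mrc(Y)$.
\end{thm}

\begin{proof}
Every component of a Hilbert scheme of points is birational to $\cZ_0\times\mathrm{Sym}^r\AA^n$, where $\cZ_0$ is a component whose general member has no reduced points. Conversely, every such product is birational to a component. So $\mathsf{M}_n(d)$ is nondecreasing, and it suffices to treat one value $d\leq D(\tau+1+\operatorname{width}F)$.

Shift $F$ so that it begins in degree $\tau+1$. Then $F=I_0/I_\Gamma\subset A_\Gamma$ for an ideal $I_0\subset S$, whose colength $d$ satisfies this bound. Let $\sH$ parametrize tuples $(I,f_1,\ldots,f_{n-1})$, where $I\in\Hilb_d(\AA^n)$ and the $f_i\in I$ are polynomials of degrees at most $(d+k,\ldots,d+k,d+a)$. It is a vector bundle over $\Hilb_d(\AA^n)$, so it suffices to find a component of $\sH$ which dominates $MRC(Y)$.

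Let $\mathbb{G}_m$ act on $\sH$ by scaling the variables, normalized so that homogeneous $f_i$ of degrees $(k,\ldots,k,a)$ are fixed. Limits as $t\to0$ are given by terms of lowest order, and limits as $t\to\infty$ by terms of highest degree. Our pair gives a fixed point $u_0$. Near $u_0$, the fixed locus maps to $\cP$ by $I\mapsto I/(f_1,\ldots,f_{n-1})$, and the fibres are the choices of equations for $\Gamma$. Let $Y'\ni u_0$ be the component of the fixed locus over $Y$, and let $\cZ$ be a component of $\sH$ containing $Y'$. Choose an invariant affine neighbourhood $U$ of $u_0$.

\smallskip
\noindent{\em Step 1: the points which flow to $u_0$.}
Let $U^-\subseteq U$ be the closed cone of points with limit $u_0$ as $t\to\infty$. Consider the vector space
$$\mathbb{V}=\CC^n\oplus(S_{<a-k})^{n-2}\oplus\Hom(F,A_\Gamma)_{<0}\, ,\qquad r=\dim\mathbb{V}\, .$$
An element $(c,p,\psi)\in\mathbb{V}$ modifies $u_0$ as follows: replace $F$ by $(1+\psi)F$, replace $f_{n-1}$ by $f_{n-1}+\sum p_if_i$, and translate by $c$. This defines a morphism $\mathbb{V}\to U^-$.

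The morphism is surjective, because the homogenization of a point of $U^-$ is a lift of the rigid pair $(\Gamma,F)$. It is injective as well. Indeed, the vertex of the curve determines $c$, and then the equations determine $p$. If $(1+\psi)F=(1+\psi')F$ and $\psi\neq\psi'$, then the top component of $\psi-\psi'$ is a nonzero endomorphism of $F$ of negative degree, which is impossible. Hence $\dim U^-=r$.

\smallskip
\noindent{\em Step 2: an attracting slice.}
Grade $\cO(U)$ so that the functions of negative degree tend to zero as $t\to\infty$. Choose homogeneous functions $z_1,\ldots,z_r$ of negative degree whose only common zero on $U^-$ is $u_0$. Let $U'=\Spec R$ be their reduced zero locus in $U$.

The proper morphism $\Proj R_{\leq0}\to\Spec R_0$ has empty fibre over the image of $u_0$. Otherwise, some function of negative degree would be nonzero at a point $u\in U'$ whose orbit closure contains $u_0$. This would give $u\in U^-\cap U'$ and $u\neq u_0$. So the fibres are also empty nearby, which means that all functions of negative degree vanish on a neighbourhood of $u_0$ in $U'$. On this neighbourhood, the limit as $t\to 0$ exists and defines a morphism to the fixed locus.

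\smallskip
\noindent{\em Step 3: moving points into the slice.}
Let $\mathcal{A}=\cO_U[x]/(f_1,\ldots,f_{n-1})$, and let $\mathcal{F}\subset\mathcal{A}$ be the ideal of the universal subscheme $Z$. For $u$ near $u_0$, the $f_i$ form a regular sequence along $Z_u$. Therefore
$$\Hom(\mathcal{F},\mathcal{A})/\mathcal{A}=\Ext^1_{\mathcal{A}}(\cO_Z,\mathcal{A})$$
is the relative canonical module of $Z$, and commutes with base change. So a basis of $\Hom(F,A_\Gamma)_{<0}$ extends to homomorphisms $\mathcal{F}\to\mathcal{A}$ near $u_0$, and the modifications of Step 1 can be applied to every nearby $u$.

The resulting family of subschemes is quasi-finite at the origin of the fibre over $(u_0,0)\in U\times\mathbb{V}$. It is flat there, because $1+\psi$ is injective on that fibre. Over an \'etale neighbourhood $(V,v_0)$ of $(u_0,0)$, it thus has an open and closed part which is finite and flat of degree $d$. This gives a morphism $\alpha\colon V\to U$ with the following property. If $v$ lies over $u$, then, up to translation, $\alpha(v)$ and $u$ have the same curve, and $\mathcal{F}_{\alpha(v)}\cong\mathcal{F}_u$ at every point of $Z_{\alpha(v)}$.

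The part of $V$ over $\cZ$ has pure dimension $\dim\cZ+r$. Cut it by the $r$ equations $z_i\circ\alpha=0$. The result contains the preimage of $Y'\times\{0\}$ near $v_0$. Let $V'$ be an irreducible component of it which contains a branch of this preimage through $v_0$. Then $\dim V'\geq\dim\cZ$, and by Step 1 the point $v_0$ is isolated in the fibre of $V'$ over $u_0$. So $V'\to\cZ$ is dominant and generically finite. After shrinking $V'$, Step 2 gives a morphism
$$\beta\colon V'\to\cP\, ,\qquad v\mapsto\lim_{t\to0}t\cdot\alpha(v)\, .$$
The closure of its image is irreducible and contains $Y$, hence equals $Y$.

\smallskip
\noindent{\em Step 4: descent to $\cZ$.}
Let $u\in\cZ$ be very general, and let $v\in V'$ lie over $u$. Up to translation, $Z_{\alpha(v)}$ is supported at one point $q$, at which $f_1,\ldots,f_{n-2}$ have multiplicity $k$.

The point $q$ depends only on $u$. Indeed, $V(f_1)$ is smooth outside $Z_u$ by Bertini's theorem, so $q\in Z_u$. The derivatives of order $<k$ of $f_1,\ldots,f_{n-2}$ cut out a subscheme of $Z_u$ containing $q$. For $u_0$, this subscheme is the reduced origin, because $C$ is not a cone. By semicontinuity, it has length at most one for $u$.

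Now let $v_1,v_2$ lie over $u$, and write $\beta(v_i)=(\Gamma_i,F_i)$. Both $\Gamma_i$ equal the projectivized tangent cone of the curve of $u$ at $q$. The lattices $F_1,F_2$ are the modules of initial forms of two isomorphic ideals of the completed local ring of this curve. The two ideals differ by a unit $\theta$ of the total ring of fractions $\prod_{p\in\Gamma_1}\CC(\!(t)\!)$. If $\theta$ had negative order on some branch, its component of lowest degree would be a nonzero homomorphism $F_1\to F_2$ of negative degree. This is impossible because $Y$ is balanced. The same applies to $\theta^{-1}$. So $\theta$ has order zero on every branch, and $F_1,F_2$ lie in one orbit of the torus $(\CC^*)^{\Gamma_1}$.

This orbit is a rational subvariety of $Y$ through a very general point. Hence $\beta(v_1)$ and $\beta(v_2)$ have the same image in $MRC(Y)$, and the dominant map $V'\dashrightarrow MRC(Y)$ factors through $\cZ$.
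\end{proof}

\section{Rational curves in families of Jacobians}\label{SectionJacobians}

Let $T_0$ be a variety carrying a smooth family of curves of genus at least $2$. Let $T\to T_0$ be a dominant morphism, and suppose that the generic curve over $T$ carries line bundles $L_1,\ldots,L_s$. We call them {\em independent} if, for general $[C]\in T_0$, they define a dominant map from the fibre of $T$ to a component of $\Pic(C)^s$.

Consider a covering family $W=\P^1\times U\dashrightarrow T$. We shrink $U$ freely. Let $\pi\colon\cX\to W$ be a smooth model, projective over $W$, of the induced family of curves. Let $R=\P^1\times\{u\}$ for general $u$, and let $X\to R$ be the corresponding fibred surface, with invariants $\cH$ and $\chi$. For a divisor $B\subset W$ which is \'etale over $U$, let $|B|$ be the number of points of $B\cap R$.

\begin{lemma}\label{LemmaDegree}
Assume that $L_1,\ldots,L_s$ are independent. Let $\cT=T_W(-\log B)$, where $B$ may be empty. Let $\cK\subseteq\cT$ be a saturated subsheaf which generically contains the vector fields tangent to the fibres of $W\dashrightarrow T_0$. Suppose that, locally on $W$, every section of $\cK$ lifts to a regular vector field on some birational model of $\cX$ which is proper over $W$. Then
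$$\deg(\cT/\cK)|_R\ \geq\ s\chi-|B|\, .$$
\end{lemma}

\begin{proof}
Vector fields lift to functorial resolutions \cite[Chapter 3]{KollarRes}, so we may take the model to be smooth. Extend $L_i$ to it, and contract the lifted field with $c_1(L_i)\in H^1(\Omega^1)$. The result is a regular section of $R^1\pi_*\cO$, a sheaf which is the same for all smooth models. Generically, this section is the derivative of $L_i$ along the field. We obtain a homomorphism $\cK|_R\to(\cH^\vee)^{s}$, which is generically surjective by independence. If $\cK_0$ is its kernel, then $\deg(\cK|_R/\cK_0)\leq-s\chi$.

On the other hand, $T_W|_R/\cK_0$ is globally generated, and contains $\cT|_R/\cK_0$ with colength $|B|$. Hence $\deg(\cT|_R/\cK_0)\geq-|B|$. Subtracting the two inequalities gives the claim.
\end{proof}

\begin{prop}\label{PropThirteen}
Suppose that there are $13$ independent line bundles over $T$. Then the family of curves is trivial along every rational curve through a very general point of $T$.
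\end{prop}

\begin{proof}
It suffices to treat the general member of a covering family. Choose $B$ so that $B\cap R$ consists of the points where the relatively minimal model of $X$ has a singular fibre. By \eqref{EqNoether}, $|B|\leq12\chi$. Let $\cK\subseteq\cT=T_W(-\log B)$ consist of the fields whose Kodaira--Spencer class vanishes generically.

Choose a finite Galois cover $W'\to W$, smooth over $U$, on which the family extends to a stable family $\pi'\colon\cX'\to W'$. The pullback to $W'$ of the logarithmic tangent bundle of the stack $\overline{\mathcal{M}}_g$ is $(\pi'_*\omega_{\pi'}^{\otimes2})^\vee$. Near $B$, logarithmic vector fields lift to logarithmic vector fields on $W'$. Away from $B$, the Kodaira--Spencer map is already regular on $W$. So the pullback of $\cT/\cK$ embeds in $(\pi'_*\omega_{\pi'}^{\otimes2})^\vee$. The bundle $\pi'_*\omega_{\pi'}^{\otimes2}$ is nef on complete curves \cite[Section 4]{KollarProj}. Therefore $\deg(\cT/\cK)|_R\leq0$.

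Near $B$, a section of $\cK$ gives a field on $W'$ which is killed by the differential of $W'\to\overline{\mathcal{M}}_g$. This field lifts uniquely to $\cX'$. The lift is Galois invariant, so it descends to the quotient of $\cX'$, which is a model of $\cX$. Away from $B$, a section of $\cK$ lifts to the smooth family itself. Lemma \ref{LemmaDegree} now gives
$$0\geq13\chi-|B|\geq\chi\, .$$
Hence $\chi=0$ and $B=\emptyset$, and the relatively minimal model is a product.
\end{proof}

We return to the complete intersections of Section \ref{SectionPrelims}. Let $T$ parametrize the sets $\Gamma$ together with a partition $\Gamma=\Gamma_1\sqcup\cdots\sqcup\Gamma_r$ into parts of given sizes $|\Gamma_i|\leq g$. Let $T_0$ parametrize the curves $C$. We can form $13$ disjoint unions of parts, each with at least $g$ and fewer than $2g$ points. They involve fewer than $26g\leq D-g$ points, so they define $13$ independent line bundles on $C$. Thus Proposition \ref{PropThirteen} applies to $T$. Note also that $h^0(\cO_C(\Gamma_i))=1$ at a general point of $T$.

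\begin{cor}\label{CorCone}
Let $\Gamma=\bigsqcup\Gamma_i$ be a very general point of $T$, and let $\widetilde\Gamma=V(\tilde f_1,\ldots,\tilde f_{n-1})\subset\P^n$, where the $\tilde f_i$ reduce to the $f_i$ modulo $w$. Suppose that $\widetilde\Gamma$ is a union of curves $\widetilde\Gamma_i$ with $\widetilde\Gamma_i\cap\{w=0\}=\Gamma_i$. Then, after a translation, $(\tilde f_1,\ldots,\tilde f_{n-1})=I_\Gamma S[w]$.
\end{cor}

\begin{proof}
The surface $\Sigma=V(\tilde f_1,\ldots,\tilde f_{n-2})$ has the smooth hyperplane section $C$, so it has finitely many singular points. For a general linear form $\ell\in S$, the sections by the hyperplanes $w=t\ell$ define a rational curve in $T$ through the given point. Let $X$ be obtained from $\Sigma$ by resolving the singularities and blowing up the base points of this pencil. By Proposition \ref{PropThirteen}, there is a birational morphism $X\to C\times\P^1$ over $\P^1$.

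A general fibre of $X\to C$ meets each member of the pencil once, and misses the exceptional curves over the base points. So its image in $\Sigma$ is a line. Since $\omega_\Sigma$ is ample, these moving lines cannot lie in the smooth locus. They all pass through one singular point, and $\Sigma$ is a cone over $C$.

Project the sections $\widetilde\Gamma_i\cap\{w=t\ell\}$ from the vertex. We get a rational family of divisors on $C$, which is constant because $h^0(\cO_C(\Gamma_i))=1$. So $\widetilde\Gamma$ is the cone over $\Gamma$ as a set. It is reduced, being a generically reduced complete intersection.
\end{proof}

The next result needs only one line bundle. Its point is that the number of base points is linear in the degree, while the dimension of the Jacobian is quadratic.

\begin{prop}\label{PropPlane}
Let $C'$ be a very general plane curve of degree $e\geq100$, let $L$ be a very general line bundle of a given degree on $C'$, and let $\Delta\subset C'$ be a very general set of at least $42e$ points. Consider the relative Picard variety of the family of smooth curves of degree $e$ containing $\Delta$. Every rational curve in it through $(C',L)$ is constant.
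\end{prop}

\begin{proof}
Here $S$ has three variables. Let $E$ be a product of $14$ general cubics, and let $q_0$ be a general form of degree $e$. The forms of degree $e$ vanishing at the $42e$ points $V(E,q_0)$ make up the space $\CC q_0\oplus E\,S_{e-42}$. Let $T$ be the relative Picard variety of the smooth curves
$$q=q_0+E\varphi=0\, ,\qquad\varphi\in S_{e-42}\, .$$

It suffices to prove that $T$ is not uniruled. To see this, choose a subset of $V(E,q_0)$ which imposes independent conditions and defines the same linear system. Moving it to a very general set $\Delta_1$ of the same size exhibits $T$ as a smooth specialization of the relative Picard variety for $\Delta_1$. After compactifying this family, covering rational curves specialize to covering rational curves on every component of the special fibre. So the variety for $\Delta_1$ is not uniruled either. Finally, we may take $\Delta_1\subseteq\Delta$, and then $(C',L)$ is a very general point of that variety.

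Suppose that $W\dashrightarrow T$ is a covering family of nonconstant rational curves. The generic curve has a rational point, so it carries a universal line bundle. We regard $\varphi$ as a rational function on $W$. Let $B_\infty$ be its reduced polar divisor, and set $\nu=|B_\infty|$. Since Jacobians contain no rational curves, $\nu\geq1$.

Let $\cK\subseteq T_W$ consist of the fields $\xi$ with $\xi(\varphi)=0$. Viewed on $\P^2\times W$, they are tangent to the closure of the family of curves. By Lemma \ref{LemmaDegree}, $\deg(T_W/\cK)|_R\geq\chi$. Let $\cN$ be the image of $T_W(-\log B_\infty)|_R$ in $(T_W/\cK)|_R$. Then
\begin{equation}\label{EqN}
\deg\cN\geq\chi-\nu\, .
\end{equation}
We view $\cN$ as a subsheaf of $S_{e-42}\otimes\CC(R)$, by $\xi\mapsto\xi(\varphi)$.

Let $\Omega$ be the standard generator of $\omega_{\P^2}(3)$. We claim that, for each nonzero $\gamma\in S_{39}$, the formula
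\begin{equation}\label{EqEta}
\xi\ \longmapsto\ \eta_\xi=\Res\frac{\gamma\,\xi(\varphi)\,\Omega}{q}
\end{equation}
defines an injection $\cN\to\cH$. Only the regularity of $\eta_\xi$ needs proof: if $t$ is a local coordinate on $R$, the form $\eta_\xi\wedge dt$ must be regular on $X$.

Choose $B\supseteq B_\infty$ and $\cX$ so that $\cX$ is the smooth family of plane curves outside $B$, there is a morphism $h\colon\cX\to\P^2$, and $\pi^{-1}(B)$ has simple normal crossings relative to $U$. The $2$-form $\sigma=h^*(\gamma\Omega/E)$ has logarithmic poles, because $V(E)$ has normal crossings. Away from $B_\infty$, every divisor in $h^{-1}V(E)$ is contracted to a point of $V(E,q_0)$. Near such a point, $\gamma\Omega/E$ is a multiple of $y\cdot d\log E\wedge d\log y$, where $y$ is a second local coordinate. So $\sigma$ has no pole along such a divisor. Thus the poles of $\sigma$ are logarithmic and lie over $B_\infty$.

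Differentiating the equation $q=0$ shows that, up to sign, $\eta_\xi$ is the restriction to the fibres of the contraction $\iota_{\tilde\xi}\sigma$, for any local lift $\tilde\xi$ of $\xi$. If $\xi$ is tangent to $B$, we can choose $\tilde\xi$ tangent to all components of $\pi^{-1}(B)$. Then $\iota_{\tilde\xi}\sigma$ is a logarithmic $1$-form. Taking $t$ to vanish at the point of $B$, its wedge product with $dt=t\,d\log t$ is regular on $X$. If $\xi=\partial_t$, then $\eta_\xi\wedge dt=\pm\sigma|_X$, which is regular away from $B_\infty$. These two kinds of fields generate $T_W(-\log B_\infty)$, and the claim follows.

We now bound $\chi$ in two ways. By \eqref{EqN}, the cokernel $\mathcal{Q}_\gamma$ of \eqref{EqEta} has degree at most $\nu$, and it is globally generated. For $e$ general forms $\gamma_1,\ldots,\gamma_e$, the map $\cH\to\bigoplus\mathcal{Q}_{\gamma_i}$ is injective, since no nonzero form of degree $e-3$ is divisible by all the $\gamma_i$. Its cokernel is globally generated, so it has nonnegative degree. Hence
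\begin{equation}\label{EqUpper}
\chi\leq e\nu\, .
\end{equation}

On the other hand, the image in $\P^2$ of a fibre over $B_\infty$ contains $V(E)$. Such a fibre has at least $14$ components of positive genus, and they survive in the relatively minimal model. By \eqref{EqNoether}, $12\chi\geq13\nu$. Then \eqref{EqN} gives $\deg\cN>0$, so $\cN$ has a nonzero section. Let $H=h^*\cO(1)|_X$. Applying \eqref{EqEta} to this section for all $\gamma$ shows that $\omega_0-39H$ is effective on $X$. Since $\omega_0$ is nef, $\omega_0^2\geq39\,\omega_0\cdot H$.

The Hodge index theorem, applied to the nef classes $\omega_0$, $H$, and a fibre $X_t$, gives
$$2\,(\omega_0\cdot H)(H\cdot X_t)\geq(\omega_0\cdot X_t)\,H^2\, .$$
We have $H\cdot X_t=e$ and $\omega_0\cdot X_t=e(e-3)$. Also $H^2$ is the degree of the map $R\to|\cO_{\P^2}(e)|$, which is at least $\nu$. Therefore
$$\chi\geq\frac{\omega_0^2}{12}\geq\frac{39(e-3)}{24}\,\nu>e\nu\, ,$$
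contradicting \eqref{EqUpper}.
\end{proof}

\section{Components of large MRC dimension}\label{SectionComponents}

We can now state the main result.

\begin{thm}\label{MainTheorem}
For every $n\geq3$, there is a constant $c_n>0$ such that, for all $d\gg0$, the Hilbert scheme $\Hilb_d(\AA^n)$ over $\CC$ has an irreducible component of MRC dimension at least $c_nd^{2-2/n}$.
\end{thm}

We construct the families of lattices required by Theorem \ref{TheoremReduction}, first for $n=3$ and then for $n\geq4$.

\subsection*{Three variables}
Here $a=14k$ and $D=14k^2$. For $i=1,\ldots,30$, set
$$m_i=40+4i\, ,\qquad e_i=\frac{D}{30\,m_i}\, .$$
Call $k$ {\em admissible} if it is large and divisible by $30\prod m_i$.

\begin{prop}\label{PropThree}
Let $n=3$, and let $k$ be admissible. For a suitable Hilbert function, $\cP$ has a balanced component $Y$ which contains a rigid pair of width at most $160$ and satisfies $\mrc(Y)\geq ck^4$. The constant $c>0$ is independent of $k$.
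\end{prop}

\begin{proof}
Choose a very general $\Gamma$, and divide it into $30$ parts $\Gamma_i$ of size $m_ie_i=7k^2/15\leq g$. Each $\Gamma_i$ is a very general subset of $\P^2$, since $g<\dim|\cO_{\P^2}(k)|$. Choose a very general curve $C_i\supset\Gamma_i$ of degree $e_i$. It is smooth and misses the other parts. Choose a very general line bundle $L_i$ of degree $g(C_i)-1+e_i$ on it.

The bundle $L_i(-1)$ has no cohomology. So $M_i=\bigoplus_jH^0(L_i(j))$ has a resolution
$$0\to S(-1)^{e_i}\xrightarrow{\ P_i\ }S^{e_i}\to M_i\to0\, ,$$
and $\det P_i$ is the equation of $C_i$ \cite[Proposition 3.1]{Beauville}. The bundle $L_i(m_i)(-\Gamma_i)$ is also general of the same degree, so its module $M_i'$ has a resolution of the same shape. A trivialization of $L_i|_{\Gamma_i}$ makes $G_i=M_i/M_i'(-m_i)$ a lattice on $\Gamma_i$, with
$$\dim(G_i)_j=(j+1)e_i\qquad\text{for } 0\leq j\leq m_i-1\, .$$
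Set $F_i=G_i(m_i/2)$ and $F=\bigoplus F_i$. The pairs $(\Gamma,F)$ obtained from all these choices form an irreducible family. Let $Y\subseteq\cP$ be its closure.

Every $F_i$ has slope $-1/2$. For $\Delta\subseteq\Gamma_i$, the bundles $L_i(j)(-\Delta)$ are general, so $\dim(F_i|_\Delta)_j=\min(|\Delta|,\dim(F_i)_j)$. It follows that each $F_i$, and hence $F$, is semistable.

\smallskip
\noindent{\em The summands do not mix.}
We claim that
\begin{equation}\label{EqOrth}
\Ext^1_S(F_i,F_j)_{\leq0}=0\qquad\text{for } i\neq j\, .
\end{equation}
By local duality, the graded dual of $\Lambda_{\Gamma_j}/G_j=H^1_\mfm(G_j)$ is $G_j^\dagger(m_j-2)$, where $G_j^\dagger=\Ext^2_S(G_j,S)(-m_j-1)$. Write $M^{T}$ for the cokernel of the transpose of the linear matrix presenting $M$, generated in degree $0$. Dualizing the definition of $G_j$ gives
$$G_j^\dagger=(M_j')^{T}/M_j^{T}(-m_j)\, .$$
So $G_j^\dagger$ is a lattice on $\Gamma_j$ with the same Hilbert function as $G_j$.

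The module $G_i\otimes G_j^\dagger$ is a quotient of $G_i\otimes(M_j')^{T}$, the cokernel of a linear map $G_i(-1)^{e_j}\to G_i^{e_j}$. This map is invertible on $\Lambda_{\Gamma_i}^{e_j}$, because $C_j$ misses $\Gamma_i$. Since $G_i$ agrees with $\Lambda_{\Gamma_i}$ in degrees $\geq m_i-1$, the cokernel vanishes in degrees $\geq m_i$. In the same way, $M_i\otimes G_j^\dagger$ vanishes in degrees $\geq m_j$. So $G_i\otimes G_j^\dagger$ vanishes in degrees $\geq\min(m_i,m_j)$.

By \eqref{EqExtS}, $\Ext^1_S(G_i,G_j)$ is the graded dual of $(G_i\otimes G_j^\dagger)(m_j-2)$, so it lives in degrees $\geq m_j-1-\min(m_i,m_j)$. After the shifts, $\Ext^1_S(F_i,F_j)$ lives in degrees $\geq|m_i-m_j|/2-1\geq1$. This proves \eqref{EqOrth}.

By (D1), every deformation and every lift of $F$ is a direct sum of deformations or lifts of the $F_i$. A nearby deformation of $G_i$ is again generated by $e_i$ elements of degree $0$, with exactly $e_i$ linear relations. These present a line bundle on a smooth plane curve through the support, so the deformation is again of the form described above. Hence $Y$ is a component of $\cP$. It is balanced by Lemma \ref{LemmaBalanced}(a).

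\smallskip
\noindent{\em Rigidity.}
Consider a lift of $(\Gamma,F)$, and write $\widetilde F=\bigoplus\widetilde F_i$. The supports of the $\widetilde F_i$ decompose $\widetilde\Gamma$ as in Corollary \ref{CorCone}. So, after a translation, $\widetilde\Gamma$ is the cone with ideal $I_\Gamma S[w]$.

The linear relations of $\widetilde F_i$ form a matrix $P_i+wB_i$, with $B_i$ constant. Up to shift, its cokernel $\widetilde M_i$ surjects onto $\widetilde F_i$. So $\det(P_i+wB_i)$ vanishes on the cone over $\Gamma_i$. For each linear form $\ell$, the matrices $P_i+t\ell B_i$ therefore define a rational curve through $(C_i,L_i)$ in the relative Picard variety of curves containing $\Gamma_i$. Since $m_i\geq42$, it is constant by Proposition \ref{PropPlane}. Hence the surface $\det(P_i+wB_i)=0$ is the cone over $C_i$.

Away from the vertex, $\widetilde M_i$ defines a line bundle on the total space of a line bundle over $C_i$. It must be the pullback of $L_i$. Both $\widetilde M_i$ and $M_i[w]$ are Cohen--Macaulay, so they are isomorphic. Finally, up to shift, $\widetilde F_i$ is the quotient of $\widetilde M_i\otimes A_{\Gamma_i}[w]$ by its torsion. Hence $\widetilde F_i\cong F_i[w]$, and the pair is rigid.

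\smallskip
\noindent{\em The MRC dimension.}
A general point of $Y$ determines the partition and the pairs $(C_i,L_i)$. Consider a rational curve through a very general point of $Y$. By Proposition \ref{PropThirteen}, the abstract curve $C$ is constant along it. Then the line bundles $\cO_C(1)$ and $\cO_C(\Gamma_i)$ are constant, and so are the divisors $\Gamma_i$. After applying an element of $\mathrm{PGL}_3(\CC(t))$, the sets $\Gamma_i\subset\P^2$ are constant. By Proposition \ref{PropPlane}, so are the pairs $(C_i,L_i)$.

Thus only the coordinates and the $D$ trivializations can vary along the curve. The general fibre of $Y\dashrightarrow MRC(Y)$ therefore has dimension at most $D+8$. Since $\dim Y\geq g(C_1)$ and $e_1=7k^2/660$, we get
$$\mrc(Y)\geq\binom{e_1-1}{2}-14k^2-8\geq ck^4\, .\qedhere$$
\end{proof}

\subsection*{Four or more variables}
We store a point of the family of Proposition \ref{PropThree} in a module of finite length, and attach a bounded set of points of $\Gamma$ to each basis vector of this module.

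Let $n\geq4$ and $\lambda=100n$. Let $\mfp=(x_1,\ldots,x_{n-1})$ be the ideal of the point $o=(0:\cdots:0:1)$. For $\lambda-164\leq l\leq\lambda$, a {\em block of level $l$} is a very general set $\Delta\subset\P^{n-1}$ of $\dim S_l-h$ points, where $h\in\{2\lambda+2,2\lambda+3\}$. Note that $h\leq l^2/4$, so $|\Delta|>\dim S_{l-1}$. Thus $A_\Delta$ agrees with $S$ in degrees $<l$, and with $\Lambda_\Delta$ in degrees $\geq l$.

\begin{lemma}\label{LemmaBlocks}
Let $(\Delta,\Delta')$ be a very general pair of blocks, of levels $l$ and $l'$.
\begin{enumerate}
\item[(a)] Every homomorphism $\mfp A_\Delta\to\Lambda_{\Delta'}/\mfp A_{\Delta'}$ of degree $<l'-l$ is zero.
\item[(b)] Every homomorphism $\mfp A_\Delta\to\Lambda_\Delta/\mfp A_\Delta$ of negative degree is multiplication by an element of $\Lambda_\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\Theta=(I_\Delta\cap\mfp)_l$. Some form in $(I_\Delta)_l$ does not vanish at $o$, so $A_\Delta/\mfp A_\Delta=\CC[x_n]/(x_n^l)$. Since $h\geq n$, the general set $\Delta\cup\{o\}$ lies in a reduced complete intersection of $n-1$ forms of degree $l$. Hence the differentials of the elements of $\Theta$ span the cotangent space at $o$.

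We first prove the following statement.
\begin{equation}\label{EqColon}
\text{If $\xi\in\Lambda_{\Delta'}$ has degree $<l'-l$ and $\Theta\xi\subseteq A_{\Delta'}$, then $\xi\in A_{\Delta'}$.}
\end{equation}
In each degree, this asserts the injectivity of a multiplication map on $H^1_\mfm(A_{\Delta'})=\Lambda_{\Delta'}/A_{\Delta'}$. We may check it after a specialization which preserves the Hilbert functions and $\dim\Theta$. An ideal generated by an Artinian monomial ideal in $n-1$ of the variables is a limit of ideals of reduced points with the same Hilbert function \cite{Hartshorne}.

Specialize $I_\Delta$ to a monomial ideal in the variables other than $x_3$. It is generated by all their monomials of degree $l+1$, and by $h$ monomials of degree $l$ which include
$$x_n^l\, ,\qquad x_1^{l-s}x_2^s\quad(0\leq s\leq l)\, ,\qquad x_1^{l-s}x_2^{s-1}x_n\quad(1\leq s\leq l)\, .$$
The presence of $x_n^l$ keeps $\dim\Theta=h-1$. Specialize $I_{\Delta'}$ to a monomial ideal $I'$ in $x_2,\ldots,x_n$. It is generated by all their monomials of degree $l'+1$, and by the required number of monomials of degree $l'$, all with odd exponent of $x_2$. At least $(l')^2/4$ such monomials are available.

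A basis of $H^1_\mfm(S/I')$ consists of the monomials $u\,x_1^{-b}$, where $b\geq1$ and $u\notin I'$ is a monomial in $x_2,\ldots,x_n$. Suppose that $\deg u-b<l'-l$, and set $s=\min(l,l'-\deg u)$. Then $l-s<b$. If $s=0$, multiplication by $x_1^l$ does not kill $u\,x_1^{-b}$. If $s\geq1$, one of $u\,x_2^s$ and $u\,x_2^{s-1}x_n$ has even exponent of $x_2$. It has degree at most $l'$, so it is not in $I'$. In both cases, some monomial of $\Theta$ does not kill $u\,x_1^{-b}$. The multigrading now gives \eqref{EqColon}.

Let $\psi$ be a homomorphism of degree $\delta$ as in (a) or (b). In case (b), put $\Delta'=\Delta$. For $r<n$, choose a representative $\xi_r\in\Lambda_{\Delta'}$ of $\psi(x_r)$. The elements $x_r\xi_s-x_s\xi_r$ lie in $A_{\Delta'}$ and form a Koszul $2$-cocycle for $x_1,\ldots,x_{n-1}$. Since $\delta+3\leq166<l'$, it is a cocycle with values in $S$. It is a coboundary, because $n-1\geq3$. After changing the $\xi_r$ by elements of $A_{\Delta'}$, we thus have $x_r\xi_s=x_s\xi_r$. So $\psi$ agrees modulo $A_{\Delta'}$ with multiplication by some $\xi\in\Lambda_{\Delta'}$ of degree $\delta$.

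In case (a), $\psi$ kills $\Theta$, so $\xi\in A_{\Delta'}$ by \eqref{EqColon}. In case (b), we subtract multiplication by $\xi$. In both cases, $\psi$ now takes values in $A_{\Delta'}/\mfp A_{\Delta'}=\CC[x_n]/(x_n^{l'})$. Write $\psi(x_r)=c_rx_n^{\delta+1}$. For $f\in\Theta$, we have
$$0=\psi(f)=\Big(\sum_{r<n}c_r\,\frac{\partial f}{\partial x_r}(o)\Big)x_n^{l+\delta}\, .$$
As $l+\delta<l'$ and the differentials span the cotangent space, all $c_r$ vanish.
\end{proof}

\begin{prop}\label{PropHigher}
Let $n\geq4$, and let $k$ be large. For a suitable Hilbert function, $\cP$ has a balanced component $Y$ which contains a rigid pair of width at most $100n$ and satisfies $\mrc(Y)\geq ck^{2n-2}$. The constant $c>0$ depends only on $n$.
\end{prop}

\begin{proof}
Let $S'=\CC[x_1,x_2,x_3]$. Let $Y_3$ be the component given by Proposition \ref{PropThree} for an admissible integer $\kappa$, to be chosen below.

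\smallskip
\noindent{\em Encoding $Y_3$ in a module.}
Shift the lattices of $Y_3$ so that they begin in degree $15\kappa-1$. A general point of $Y_3$ then corresponds to an ideal $J\subset S'$, generated by the lattice and by a regular sequence of degrees $\kappa$ and $14\kappa$. Set $j_0=15\kappa-3$ and $J'=J_{\geq j_0}$.

The ideal $J'$ determines $J$, since $J_{j_0}$ cuts out the complete intersection. All syzygies of $J$ have degree at least $15\kappa$. Hence
$$\Ext^1_{S'}(\CC,S'/J)_j=\Tor_2^{S'}(S'/J,\CC)_{j+3}=0\qquad\text{for } j<j_0\, ,$$
and so $\Ext^1_{S'}(J/J',S'/J)_0=0$. By (D1), every deformation of the ideal $J'$ is the truncation of a deformation of $J$. Therefore $J\mapsto J'$ maps $Y_3$ birationally onto a component of the graded Hilbert scheme of $S'$.

The ideal $J'$ contains all forms of degree $j_0+161$. So $\Tor_r(J',\CC)$ lives in degrees $\leq j_0+163$ for $r\leq2$. Let $N$ be the module $J'/J'_{>j_0+163}$, shifted into the degrees $1,\ldots,164$. Its length is $O(\kappa^2)$.

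\smallskip
\noindent{\em The lattice.}
Let $N^+$ be the direct sum of $N$ and some copies of $\CC$ in degree $0$. Choose a homogeneous basis $v_\alpha$ of $N^+$, with degrees $j_\alpha$. We want to divide a very general $\Gamma\subset\P^{n-1}$ into blocks $\Gamma_\alpha$ of levels $\lambda-j_\alpha$.

The sizes of blocks are bounded in terms of $n$. So we can choose an admissible $\kappa$, with $\kappa^2\geq c'k^{n-1}$ for some $c'=c'(n)>0$, such that the basis of $N$ uses at most half of $\Gamma$. Blocks of level $\lambda$ come in two consecutive sizes, so they can fill the rest of $\Gamma$ exactly. This fixes the number of copies of $\CC$. Any two of the blocks form a very general pair.

Let $Q=N^+\otimes\CC[x_n]$, an $S$-module on which $x_4,\ldots,x_{n-1}$ act by zero. Sending generators to the $v_\alpha$ gives surjections
$$\Phi=\bigoplus_\alpha S(-j_\alpha)\to Q\, ,\qquad\bigoplus_\alpha A_{\Gamma_\alpha}(-j_\alpha)\to Q/Q_{\geq\lambda}\, .$$
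Let $M$ and $F$ be their kernels. Then $F$ is a lattice on $\Gamma$ of width at most $\lambda$, and $M\to F$ is bijective in degrees $<\lambda$.

Keeping $\Gamma$ fixed and varying $J$ gives an irreducible family of pairs. Let $Y$ be a component of $\cP$ containing it. We have $F_\lambda=(\Lambda_\Gamma)_\lambda$. A nonzero form of degree $l-1$ cannot vanish at all but one point of a block of level $l$. So $Y$ is balanced by Lemma \ref{LemmaBalanced}(b).

\smallskip
\noindent{\em Rigidity.}
Order the $v_\alpha$ by decreasing degree. Initial segments of this basis span submodules of $N^+$. They induce a filtration of $F$ with quotients
$$F_\alpha=(\mfp A_{\Gamma_\alpha})(-j_\alpha)\, .$$
By Lemma \ref{LemmaBlocks}, \eqref{EqExtA}, and \eqref{EqExtS},
$$\Ext^1_S(F_\alpha,F_\beta)_{<0}=0\ \ \text{for }\alpha\neq\beta\, ,\qquad\Ext^1_{A_\Gamma}(F_\alpha,F_\beta)_{<0}=0\ \ \text{for all }\alpha,\beta\, .$$
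By the first vanishing and (D1), each step of the filtration extends to any lift $\widetilde F$. Taking supports, $\widetilde\Gamma$ is a union of curves which meet $w=0$ in the sets $\Gamma_\alpha$. By Corollary \ref{CorCone}, after a translation, $\widetilde\Gamma$ has ideal $I_\Gamma S[w]$. The second vanishing and (D2) then show that $\widetilde F$ is trivial.

\smallskip
\noindent{\em The MRC dimension.}
Consider the universal deformation of $F$ over the local ring of $\cP$ at $(\Gamma,F)$. For $r\leq2$, the module $\Tor_r(M,\CC)$ lives in degrees $\leq167<\lambda$. So (D4) gives a deformation of $M$.

The module $Q$ has codimension $n-1\geq3$. Hence $\Ext^1_S(M,\Phi)=0$ and $\Hom(M,\Phi)=\Hom(\Phi,\Phi)$. By (D3), we obtain a deformation of $Q$, unique up to isomorphism. Divide it by the nonzerodivisor $x_n$, discard degree $0$, and restrict scalars to $S'$. This gives a deformation of $N$, and then, by (D4), one of the module $J'$. Finally, $\Ext^1_{S'}(J',S')=0$ and $\Hom(J',S')_0=\CC$, so (D3) gives a unique deformation of the ideal $J'\subset S'$.

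We have constructed a morphism from a neighbourhood of $(\Gamma,F)$ in $Y$ to the graded Hilbert scheme of $S'$. It sends the lattice built from $J$ to $J'$. The closure of its image is irreducible and contains a component birational to $Y_3$. Thus $Y$ dominates $Y_3$, and $\mrc(Y)\geq\mrc(Y_3)$. By Proposition \ref{PropThree}, this is at least a constant times $\kappa^4\geq(c')^2k^{2n-2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Apply Theorem \ref{TheoremReduction} to the components of Propositions \ref{PropThree} and \ref{PropHigher}. We have $D=O(k^{n-1})$ and $\tau=O(k)$, and the widths are bounded. So there are $b,c>0$, depending only on $n$, such that
$$\mathsf{M}_n(d)\geq ck^{2n-2}\qquad\text{for all admissible $k$ and all } d\geq bk^n\, .$$
Given a large $d$, take the largest admissible $k$ with $bk^n\leq d$. Then $k\geq\frac12(d/b)^{1/n}$, and the theorem follows.
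\end{proof}

\section{Questions}

Theorem \ref{MainTheorem} and \eqref{EqBI} determine the order of growth of $\mathsf{M}_n(d)$, but not the constant. The value of $c_n$ given by the proof is very small.

\begin{question}
Does $\mathsf{M}_n(d)/\dim\Hilb_d(\AA^n)$ converge as $d\to\infty$? Does it stay bounded away from $1$?
\end{question}

The proof gives dominant maps from components of the Hilbert scheme, and does not identify the birational types of these components. In three variables, rigidity comes from the absence of rational curves, so the method only handles families which are already far from rational. In particular, it does not settle the following case of a question of \cite{FPS}.

\begin{question}
Is every non-uniruled variety over $\overline{\mathbb{Q}}$ birational to the MRC quotient of a component of $\Hilb_d(\AA^3)$, for some $d$?
\end{question}

\begin{thebibliography}{99}

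\bibitem{ACGH} E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, {\em Geometry of algebraic curves I}, Springer, 1985.

\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, {\em Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{Beauville} A. Beauville, {\em Determinantal hypersurfaces}, Michigan Math. J. 48 (2000), 39--64.

\bibitem{Benzo} L. Benzo, {\em Uniruledness of some moduli spaces of stable pointed curves}, arXiv:1206.1424.

\bibitem{BI} J. Brian\c{c}on, A. Iarrobino, {\em Dimension of the punctual Hilbert scheme}, J. Algebra 55 (1978), 536--544.

\bibitem{Erman} D. Erman, {\em Murphy's law for Hilbert function strata in the Hilbert scheme of points}, Math. Res. Lett. 19 (2012), 1277--1281.

\bibitem{FPS} G. Farkas, R. Pandharipande, A. Sammartano, {\em Irrational components of the Hilbert scheme of points}, Forum Math. Sigma 14 (2026), e138; arXiv:2405.11997.

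\bibitem{FV} G. Farkas, A. Verra, {\em The classification of universal Jacobians over the moduli space of curves}, arXiv:1005.5354.

\bibitem{Fogarty} J. Fogarty, {\em Algebraic families on an algebraic surface}, Amer. J. Math. 90 (1968), 511--521.

\bibitem{Fujita} T. Fujita, {\em On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan 30 (1978), 779--794.

\bibitem{GHS} T. Graber, J. Harris, J. Starr, {\em Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003), 57--67.

\bibitem{HM} J. Harris, D. Mumford, {\em On the Kodaira dimension of the moduli space of curves}, Invent. Math. 67 (1982), 23--88.

\bibitem{Hartshorne} R. Hartshorne, {\em Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES 29 (1966), 5--48.

\bibitem{Iarrobino} A. Iarrobino, {\em Reducibility of the families of $0$-dimensional schemes on a variety}, Invent. Math. 15 (1972), 72--77.

\bibitem{JElementary} J. Jelisiejew, {\em Elementary components of Hilbert schemes of points}, J. London Math. Soc. 100 (2019), 249--272.

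\bibitem{JPathologies} J. Jelisiejew, {\em Pathologies on the Hilbert scheme of points}, Invent. Math. 220 (2020), 581--610.

\bibitem{JFourfolds} J. Jelisiejew, {\em Generically nonreduced components of Hilbert schemes on fourfolds}, arXiv:2406.19782.

\bibitem{JS} J. Jelisiejew, K. \v{S}ivic, {\em Components and singularities of Quot schemes and varieties of commuting matrices}, J. Reine Angew. Math. 788 (2022), 129--187.

\bibitem{KollarProj} J. Koll\'ar, {\em Projectivity of complete moduli}, J. Differential Geom. 32 (1990), 235--268.

\bibitem{Kollar} J. Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{KollarRes} J. Koll\'ar, {\em Lectures on resolution of singularities}, Princeton University Press, 2007.

\bibitem{Pinkham} H. Pinkham, {\em Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20 (1974).

\end{thebibliography}

\end{document}
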